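\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Bmer}{\mathcal B_{\mathrm{mer}}}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\J}{\mathcal J}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Nevanlinna's inverse problem with prescribed singular values]
{The inverse problem of Nevanlinna theory with prescribed singular values and multiplicities}
\author{Claude}
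\date{Autonomous unpublished manuscript}

\begin{abstract}
Drasin proved that Nevanlinna's two main theorems impose the only restrictions on the deficiencies and ramification indices of a meromorphic function. We show that the singular values can be assigned as well: any admissible data on a countable set $S$ with at least three points belong to a function whose critical and asymptotic values are exactly the points of $S$, and which obeys Drasin's growth bound. We then solve the finer problem in which the frequency of $a$-points of every multiplicity is prescribed, for every value $a$. The proof reduces both problems to rational functions and does not use Drasin's theorem. Finally, in the Eremenko--Lyubich class, these data and the set of Julia limiting directions can be prescribed independently.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $f$ be a transcendental meromorphic function in $\C$, and write $\Ch=\C\cup\{\infty\}$ and $\T=\R/(2\pi\mathbb Z)$. We use the notation $T(r,f)$, $N(r,a,f)$, $\overline N(r,a,f)$, $M(r,f)$ of value distribution theory \cite{GO,Hayman}. The \emph{deficiency} and the \emph{ramification index} of $a\in\Ch$ are
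\[
\delta(a,f):=1-\limsup_{r\to\infty}\frac{N(r,a,f)}{T(r,f)},\qquad
\theta(a,f):=\liminf_{r\to\infty}\frac{N(r,a,f)-\overline N(r,a,f)}{T(r,f)}.
\]
By Nevanlinna's two main theorems, the numbers $\delta_a=\delta(a,f)$ and $\theta_a=\theta(a,f)$ satisfy
\begin{equation}\label{eq:defect}
\delta_a,\theta_a\ge0,\qquad \delta_a+\theta_a\le1,\qquad \sum_a(\delta_a+\theta_a)\le2.
\end{equation}
We write $N_k(r,a,f)$ for the part of $N(r,a,f)$ that comes from the $a$-points of multiplicity exactly $k$.

Let $\sing(f^{-1})\subset\Ch$ be the set of critical and asymptotic values of $f$. The \emph{Speiser class} consists of the functions for which this set is finite. The class $\Bmer$ consists of those for which $\sing(f^{-1})\cap\C$ is bounded, and its entire members form the \emph{Eremenko--Lyubich class} $\Bcal$ \cite{EL}.

The inverse problem, which goes back to Nevanlinna \cite{Nev29}, asks whether all numbers satisfying \eqref{eq:defect} occur. It was first studied in the Speiser class. Nevanlinna \cite{Nev32} obtained finitely many rational deficiencies with sum $2$. Ullrich \cite{Ullrich} and Le Van Thiem \cite{LVT} used surfaces with periodic ends to include rational ramification indices. Goldberg settled the case of finitely many deficient values for functions of finite order; see \cite[Chapter~VII, Theorem~8.1]{GO} and the comments in \cite{ErL}. Fuchs and Hayman prescribed the deficiencies of an entire function \cite[Chapter~4]{Hayman}. The complete solution is due to Drasin \cite{Drasin77,Drasin98}, whose function moreover satisfies $T(r,f)\le r^{\phi(r)}$ for any given $\phi(r)\to\infty$. His method leaves the Speiser class, and his theorem places no restriction on $\sing(f^{-1})$.

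Restrictions on singular values are also central in iteration theory. Following Qiao \cite{Qiao}, let $\Lcal(f)\subset\T$ be the set of \emph{Julia limiting directions}, that is, of limits of $\arg z_n$ for sequences $z_n\to\infty$ in the Julia set $\J(f)$. Wang and Yao \cite{WY} solved the inverse problem for $\Lcal(f)$, and Huang, Wang and Yao \cite{HWY} recently solved it within $\Bcal$. It is natural to ask for the same control in Nevanlinna's problem, and to ask for more than the two numbers $\delta(a,f)$ and $\theta(a,f)$.

\begin{question}\label{q}
Can the inverse problem be solved with a prescribed set of singular values? Can one prescribe the proportion of $a$-points of each multiplicity? Are these data independent of the Julia limiting directions?
\end{question}

We answer all three parts affirmatively. Throughout the paper, $S\subset\Ch$ is a finite or countable set with at least three points, and $\phi$ is a function with $\phi(r)\to\infty$ as $r\to\infty$.

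\begin{theorem}\label{thm:defects}
Let $\delta_a,\theta_a$ satisfy \eqref{eq:defect} and vanish for $a\notin S$. Then there is a transcendental meromorphic function $f$ such that
\[
\sing(f^{-1})=S,\qquad \delta(a,f)=\delta_a,\quad \theta(a,f)=\theta_a\quad(a\in\Ch),
\]
and $T(r,f)\le r^{\phi(r)}$ for large $r$. If $\delta_\infty=1$, then $f$ can be chosen entire.
\end{theorem}

Theorem~\ref{thm:defects} contains Drasin's theorem. For finite $S$ it overlaps with Goldberg's results, but it also covers data that no function of finite order can have, such as irrational deficiencies with sum $2$; see \cite{ErL}. The control of the singular set is the best possible, because $\delta(a,f)=\theta(a,f)=0$ for $a$ outside the closure of $\sing(f^{-1})$ \cite{Selberg}.

The next result prescribes all multiplicities. As far as we know, it is new even without the assertion about singular values.

\begin{theorem}\label{thm:mult}
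For $a\in\Ch$ and $k\ge1$, let $\delta_a,q_{a,k}\ge0$, with $q_{a,1}=1$ for $a\notin S$. Suppose that
\begin{equation}\label{eq:mult}
\delta_a+\sum_{k\ge1}q_{a,k}\le1\quad(a\in\Ch),\qquad
\sum_{a}\Bigl(1-\sum_{k\ge1}\frac{q_{a,k}}k\Bigr)\le2,
\end{equation}
with equality in the last relation if $S$ is finite. Then there is a transcendental meromorphic function $f$ with $\sing(f^{-1})=S$ and $T(r,f)\le r^{\phi(r)}$ for large $r$, such that for all $a\in\Ch$ and $k\ge1$,
\[
\lim_{r\to\infty}\frac{N(r,a,f)}{T(r,f)}=1-\delta_a,\qquad
\lim_{r\to\infty}\frac{N_k(r,a,f)}{T(r,f)}=q_{a,k}.
\]
If $\delta_\infty=1$, then $f$ can be chosen entire.
\end{theorem}

The hypotheses are necessary. Indeed, \eqref{eq:mult} follows from the two main theorems, and Teichm\"uller showed that the second main theorem is an asymptotic equality in the Speiser class; see \cite{ErL}. Thus Theorem~\ref{thm:mult} is a transcendental counterpart of the Hurwitz existence problem, and it has no exceptional data. For non-entire $f$, its proof uses the recent preprint of Song, Wen and Zhang \cite{SWZ} on the Hurwitz problem in prime degree. Theorem~\ref{thm:defects} and the entire case of Theorem~\ref{thm:mult} do not depend on that work.

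Recall that $\vartheta\in\T$ is a classical \emph{Julia direction} if, in every sector about the ray $\arg z=\vartheta$, the function takes all values but at most two infinitely often.

\begin{theorem}\label{thm:directions}
Let $S\cap\C$ be bounded, and let $E\subset\T$ be nonempty and compact. Given data as in Theorem~\ref{thm:defects} or Theorem~\ref{thm:mult}, there is $f\in\Bmer$ with these data such that $\Lcal(f)=E$ and $E$ is the set of Julia directions of $f$. If $\delta_\infty=1$, then $f$ can be chosen in $\Bcal$.
\end{theorem}

This extends \cite[Theorem~1.2]{HWY}, whose construction we use. In Theorem~\ref{thm:directions} we claim neither the growth bound nor the equality $\sing(f^{-1})=S$.

Our surface is a tree of planes, each carrying a function $R(e^{-i\zeta/\kappa})$ with $R$ rational. Such periodic ends, and their quasiconformal treatment, come from the classical work cited above. The idea of letting the local order increase slowly is used by Drasin. The new step is to attach the planes one at a time, far apart, along slits running into logarithmic tracts. At each scale the surface is then governed by a polynomial $u^{m-1}(\alpha+\beta u)$, and this makes the value distribution of $f$ an average of those of the functions $R$.

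The paper is organized as follows.
\begin{itemize}
\item Section~\ref{sec:profiles} approximates the prescribed data by convex combinations of data of rational functions.
\item Section~\ref{sec:models} describes the gluing and the finite surfaces.
\item Section~\ref{sec:real} proves a general realization theorem.
\item Section~\ref{sec:inverse} deduces Theorems~\ref{thm:defects} and~\ref{thm:mult}.
\item Section~\ref{sec:dyn} treats composition with functions in $\Bcal$ and proves Theorem~\ref{thm:directions}.
\end{itemize}

\section{Some lemmas on profiles}\label{sec:profiles}

For $k\in\{1,2,\dots,\infty\}$, let $n^k(r,a,f)$ count the $a$-points in $|z|\le r$, where a point of multiplicity $j$ has weight $\min\{j,k\}$. Let $N^k$ be the integrated counting function, and put $N^0=0$. Then
\begin{equation}\label{eq:trunc}
N^\infty=N,\qquad N^1=\overline N,\qquad N_k=k\,(2N^k-N^{k-1}-N^{k+1}).
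\end{equation}
Let $A(r,f)$ be the spherical area of the image of $|z|\le r$, counted with multiplicity and normalized so that $\Ch$ has area $1$. Thus $T(r,f)=\int_1^rA(t,f)\dd t/t+O(1)$.

A \emph{profile} is a function $p:\Ch\times\{1,2,\dots,\infty\}\to[0,1]$. We use the norm
\[
\|p\|:=\sup_a\Bigl(|p(a,\infty)|+\sum_{1\le k<\infty}2^{-k}|p(a,k)|\Bigr).
\]
A \emph{block} is a nonconstant rational function $R$ whose critical values and whose \emph{end values} $R(0),R(\infty)$ lie in $S$. Its profile is
\[
p_R(a,k):=\frac1{\deg R}\sum_{w\in\C\setminus\{0\},\ R(w)=a}\min\{k,\deg_wR\}.
\]
Let $\Pcal$ be the closed convex hull of the profiles of all blocks. If $\infty\in S$, let $\Pcal_0$ be the closed convex hull of the profiles of polynomial blocks. Since $p_R(a,\cdot)\equiv1$ for all but finitely many $a$, every $p\in\Pcal$ satisfies
\begin{equation}\label{eq:tail}
\{a:p(a,\infty)<1-\varepsilon\}\ \text{is finite for each }\varepsilon>0.
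\end{equation}

A \emph{distribution} $\pi$ assigns to each $a\in\Ch$ a probability vector $\pi_a$ on the set of \emph{types} $\{1,2,\dots\}\cup\{\infty,\log\}$, with $\pi_a(1)=1$ for $a\notin S$. Its profile and its total defect are
\begin{gather*}
p_\pi(a,k):=\sum_{1\le j<\infty}\pi_a(j)\frac{\min\{j,k\}}j\quad(k<\infty),\qquad
p_\pi(a,\infty):=1-\pi_a(\log),\\
D(\pi):=\sum_a\bigl(1-p_\pi(a,1)\bigr).
\end{gather*}
Both are affine in $\pi$. We call $\pi$ \emph{admissible} if $D(\pi)\le2$, with equality when $S$ is finite. We call it \emph{elementary} if only the types $1,\infty,\log$ occur.

\begin{lemma}\label{lem:vertex}
Let $\pi$ be admissible. Then $p_\pi$ lies in the closed convex hull of the profiles of distributions $\pi'$ with the following properties: $D(\pi')=2$; $\pi'_a(1)=1$ outside a finite set; and all but at most one of the $\pi'_a$ are point masses. If $\pi$ is elementary, the $\pi'$ can be taken elementary. In any case, they can be taken to involve only finitely many types, none of them $\infty$. In both versions, $\pi_\infty(\log)=1$ implies $\pi'_\infty(\log)=1$.
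\end{lemma}

\begin{proof}
Replace $\pi_a$ by the point mass at $1$ outside a large finite subset of $S$. For the second version, also replace the type $\infty$ and all integer types greater than $K$ by $K$, where $K$ is large. These changes move the profile and $D$ arbitrarily little, and they do not increase $D$.

If now $D<2$ and $S$ is infinite, give the type $\log$ mass $(2-D)/n$ at $n$ further points of $S$, with $n$ large. If $D<2$ and $S$ is finite, mix in a small multiple of a distribution in which three values have type $\log$ and the others have type $1$; include $\infty$ among the three if $\pi_\infty(\log)=1$. In either case we restore $D=2$ by a small change of the profile.

The resulting distribution lies in the intersection of a finite product of simplices with the hyperplane $D=2$. Each vertex of this polytope lies on an edge of the product, so at most one of its components is not a point mass. The condition $\pi_\infty(\log)=1$ defines a face, and therefore passes to the vertices that are used.
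\end{proof}

\begin{proposition}\label{prop:elementary}
If $\pi$ is admissible and elementary, then $p_\pi\in\Pcal$. If also $\pi_\infty(\log)=1$, then $p_\pi\in\Pcal_0$.
\end{proposition}

\begin{proof}
Let $\pi'$ be as in the first version of Lemma~\ref{lem:vertex}. The types $1,\infty,\log$ contribute $0,1,1$ to $D$. Hence the exceptional component is concentrated on $\{1\}$ or on $\{\infty,\log\}$, and by convexity we may assume that it is a point mass too. Then exactly two values $a,b$ have type different from $1$.

Choose a M\"obius map $\Phi$ with $\Phi(\infty)=a$, $\Phi(0)=b$ and $\Phi(1)\in S$. If the types of $(a,b)$ are $(\log,\log)$, $(\log,\infty)$ or $(\infty,\infty)$, take respectively
\[
R(w)=\Phi(w),\qquad \Phi\bigl((1+w)^n\bigr),\qquad
\Phi\Bigl(\Bigl(\frac{1+w}{1-w}\Bigr)^{2n}\Bigr).
\]
These are blocks, and $p_R\to p_{\pi'}$ as $n\to\infty$. The first two are polynomials when $a=\infty$.
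\end{proof}

For general distributions we need the following existence theorem.

\begin{theorem}[{\cite[Theorem~1.1]{SWZ}}]\label{thm:hurwitz}
Let $d$ be prime. Suppose that finitely many distinct points of $\Ch$ are assigned partitions of $d$, and that the sum of $j-1$ over all parts $j$ equals $2d-2$. Then there is a rational function of degree $d$ whose local degrees over these points are given by the partitions, and which has no other critical values.
\end{theorem}

This is the genus zero case of the theorem in \cite{SWZ}, combined with the Riemann existence theorem. When one of the partitions is $(d)$, it is classical \cite[Proposition~5.2]{EKS}.

\begin{proposition}\label{prop:general}
The conclusions of Proposition~\ref{prop:elementary} hold for every admissible $\pi$.
\end{proposition}

\begin{proof}
Let $\pi'$ be as in the second version of Lemma~\ref{lem:vertex}. Choose a finite set $S'\subset S$ with at least three points outside which $\pi'_a(1)=1$. At most two values have $\pi'_a(\log)>0$, since otherwise $D(\pi')>2$.

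Let $d$ be a large prime. For $a\in S'$, form a partition of $d$ with $\lfloor d\pi'_a(j)/j\rfloor$ parts equal to $j$ for each integer type $j$, one \emph{large} part $\lfloor d\pi'_a(\log)\rfloor$ if $\pi'_a(\log)>0$, and $O(1)$ further parts equal to $1$. Let $v$ be the sum of $j-1$ over all parts, and let $l\le2$ be the number of large parts. Then $2d-O(1)\le v\le2d-l$.

If $v<2d-2$, we merge $O(1)$ parts over a value that has no large part. If $v>2d-2$, then $l<2$, so there are many parts of bounded size at least $2$, and we split at most two of them. In this way we obtain $v=2d-2$ without changing the large parts.

Theorem~\ref{thm:hurwitz} gives a rational function $R$. Precompose it with a M\"obius map so that $\{0,\infty\}$ contains the points corresponding to the large parts and otherwise consists of points corresponding to bounded parts. Then $R$ is a block and $\|p_R-p_{\pi'}\|=O(1/d)$. If $\pi'_\infty(\log)=1$, the partition over $\infty$ is $(d)$. In that case only the classical result is needed, and $R$ can be taken to be a polynomial.
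\end{proof}

\section{Sheet models}\label{sec:models}

\subsection{Sheets and slits}
Let $R$ be a block with local degree $\kappa$ at $\infty$. Its \emph{sheet} is a copy $\Pi$ of the $\zeta$-plane carrying the $2\pi\kappa$-periodic function
\[
G(\zeta):=R(e^{-i\zeta/\kappa}).
\]
This function tends to $R(\infty)$ in the upward direction $\epsilon=1$, and to $R(0)$ in the downward direction $\epsilon=-1$. The \emph{weight} of the sheet is $w:=\deg R/(\pi\kappa)\ge1/\pi$. We use the downward direction only when $R$ has local degree $1$ at both $0$ and $\infty$.

\begin{lemma}\label{lem:slit}
Let $a$ be the end value of $R$ in the direction $\epsilon$. Let $\gamma(y)=\Phi(e^y-1)$ for $y\ge0$, where $\Phi$ is a M\"obius map with $\Phi(\infty)=a$. Suppose that $\gamma(0)$ is not an end value of $R$, and that $\gamma(y)$ is neither an end value nor a critical value for $y>0$. Then there is a quasiconformal homeomorphism $\chi$ of $\C$, equal to the identity outside a vertical strip and with $\chi(\zeta)-\zeta$ bounded, such that
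\[
G(\chi(\epsilon iy))=\gamma(y)\qquad(y\ge0).
\]
\end{lemma}

\begin{proof}
We take $\epsilon=1$; the other case is symmetric. Lift $\gamma$ under $R$, starting from its end at $w=\infty$. The lift stays in $\C\setminus\{0\}$, so there is a simple curve $\omega$ with $G\circ\omega=\gamma$. Since $\Phi^{-1}(R(w))=Cw^\kappa(1+O(1/w))$, the function $\omega(y)-iy$ is bounded and its derivative tends to $0$.

Let $j$ be the local degree of $G$ at $\omega(0)$. Choose a homeomorphism $\tau$ of $[0,\infty)$, with positive derivative and smooth on $(0,\infty)$, such that $\tau(y)=y^j$ near $0$ and $\tau(y)=y$ for large $y$. Then $\omega_1=\omega\circ\tau$ is a smooth regular embedding of $[0,\infty)$.

Let $\eta_1$ be a smooth compactly supported function equal to $1$ near $0$. Let $\eta_2$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $L$, the map
\[
x+iy\longmapsto x+iy+\eta_1(x/L)\,\eta_2(y/L)\,(\omega_1(y)-iy)
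\]
is a bi-Lipschitz diffeomorphism. It takes the ray $iy$, $y\ge0$, to a smooth embedded ray that agrees with $\omega_1$ for large $y$. Two such rays differ by a compactly supported diffeomorphism, because each can be retracted along itself onto the common part by the flow of a compactly supported vector field. We thus get a bi-Lipschitz map $\chi_1$ with $\chi_1(iy)=\omega_1(y)$. Finally, precompose $\chi_1$ with the quasiconformal map $\zeta\mapsto\tau^{-1}(|\zeta|)\,\zeta/|\zeta|$.
\end{proof}

\subsection{Gluing}\label{sec:glue}
A \emph{hub} over $a\in S$ is the sheet of a block $\Phi((w+1/w)/2)$, where $\Phi$ is a M\"obius map with $\Phi(\infty)=a$ and $\Phi(\pm1)\in S$. Its function $\Phi(\cos\zeta)$ tends to $a$ in both directions.

Consider a hub over $a$ and another sheet that has end value $a$ in the direction $\epsilon$. Since $S$ has at least three points, some $b\in S$ is an end value of neither sheet. Choose one arc $\gamma$ from $b$ to $a$ that satisfies the hypotheses of Lemma~\ref{lem:slit} for both sheets. Let $t$ be a large common period. On each of the two sheets, precompose the function with $\zeta\mapsto t+\chi(\zeta-t)$, where $\chi$ is the map given by the lemma for that sheet. Both functions now equal $\gamma(y)$ at $t+\epsilon iy$. Slit both sheets along the ray $\{t+\epsilon iy:y\ge0\}$ and join them crosswise. We call this \emph{gluing at $t$}. The resulting function is continuous and quasiregular. It is a local homeomorphism at interior points of the slit, and its value at the end point $t$ is $b\in S$.

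Suppose that we are given sheets $\Pi_1,\Pi_2,\dots$, with functions $G_j$, profiles $p_j$ and weights $w_j$, and that each $\Pi_m$, $m\ge2$, is to be glued to a specified earlier sheet. We fix the arcs $\gamma$ and the maps $\chi$ once and for all. Only the positions $t_m$ remain to be chosen. We always require that $t_m>8t_{m-1}$, where $t_1:=1$, and that the strips modified at $t_m$ lie in $\{t_m/2<\re\zeta<2t_m\}$. In particular these strips are disjoint.

Let $X_m$ be the surface obtained from the first $m$ sheets, and let $g_m:X_m\to\Ch$ be the resulting map. Let $Z:X_m\to\C$ be the map that equals $\zeta$ on each sheet, and let $o$ be the origin of $\Pi_1$. With the \emph{flat} structure defined by $Z$, the surface $X_m$ is a copy of $\C$, and $Z$ is a polynomial of degree $m$ with critical values $t_2,\dots,t_m$. The set
\[
X_m(\sigma):=\{x\in X_m:|Z(x)|<\sigma\}
\]
is a topological disc for $\sigma>t_m$. The map $g_m$ is $K_m$-quasiregular, with $K_m$ independent of the positions. The conformal structure in which $g_m$ is holomorphic will be called the \emph{$g_m$-structure}.

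\subsection{Two estimates for the finite surfaces}
Let $S_m$ be the set of critical and end values of the first $m$ blocks. Choose disjoint closed spherical discs of radius at most $1/m$ about its points. If $a$ lies in the disc about $a'\in S_m$ and $a\ne a'$, put $(a^*,k^*):=(a',\infty)$. Otherwise put $(a^*,k^*):=(a,k)$.

\begin{lemma}\label{lem:count}
There is $\sigma_m$, independent of the positions, such that for $\sigma\ge\sigma_m$, $j\le m$ and all $a,k$, the count $n$ of $a$-points of $g_m$ in $\Pi_j\cap\{|Z|\le\sigma\}$, truncated at $k$, satisfies
\[
w_jp_j(a^*,k^*)\,\sigma-\sigma/m\le n\le w_jp_j(a,k)\,\sigma+\sigma/m .
\]
The normalized spherical area of the image of this set differs from $w_j\sigma$ by at most $\sigma/m$.
\end{lemma}

\begin{proof}
Each slit contains at most one $a$-point, and the maps $\chi$ move points by a bounded amount. So it suffices to consider $G_j(\zeta)=R(e^{-i\zeta/\kappa})$. The number of solutions of $e^{-i\zeta/\kappa}=w$ in $|\zeta|\le\sigma$ is at most $\sigma/(\pi\kappa)+1$ for every $w$. It equals $\sigma/(\pi\kappa)+O(1)$ uniformly for $w$ in compact subsets of $\C\setminus\{0\}$. This gives the upper bound.

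If $a^*=a$, all roots of $R(w)=a$ in $\C\setminus\{0\}$ lie in a fixed compact set. If $a^*\ne a$, the roots are simple. Then $p_j(a^*,\infty)\deg R$ of them lie in those components of the preimage of the disc about $a^*$ that contain neither $0$ nor $\infty$. This gives the lower bound. The area statement follows by integrating over $a$ and using dominated convergence.
\end{proof}

Fix a global flat coordinate on $X_m$ that vanishes at $o$. For $s>0$, let $u$ be the positive multiple of this coordinate for which $\max_{|u|=1}|Z|=s$, and write $Z=sP(u)$. Then $P$ is a polynomial of degree $m$ with $P(0)=0$ and $M(1,P)=1$. Bernstein's inequality gives
\begin{equation}\label{eq:bern}
M(\lambda,P)\le\lambda^m\quad(\lambda\ge1),\qquad M(\lambda,P)\ge\lambda^m\quad(\lambda\le1).
\end{equation}

\begin{lemma}\label{lem:round}
Fix $m\ge3$ and $t_2,\dots,t_{m-1}$. For every sufficiently large $L$, every permitted $t_m$ and every $s\ge L$, the following hold.
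\begin{enumerate}[\upshape(i)]
\item The polynomial $P$ has at least $m-1$ zeros in $|u|<m^{-3}$.
\item If $\iota:X_m(Ls)\to\C$ is injective and conformal for the $g_m$-structure, and $\iota(o)=0$, then $|\iota(u)/\iota(1)-u|\le m^{-4}$ for $|u|\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the assertions fails along a sequence with $L\to\infty$. After passing to a subsequence, $P$ converges to a nonconstant polynomial $P_\infty$.

The connected set $X_{m-1}(2t_{m-1})\subset X_m$ contains $o$ and $m-1$ zeros of $Z$, and on it $|P|\le2t_{m-1}/s\to0$. It therefore cannot cross a small circle $|u|=\varepsilon$ on which $P_\infty\ne0$. So (i) holds eventually.

By \eqref{eq:bern}, the map $\psi(u)=\iota(u)/\iota(1)$ is defined for $|u|<L^{1/m}$. It is $K_m$-quasiconformal and fixes $0$ and $1$. It is conformal except where $\re P$ lies in one of $m-1$ intervals of length $O(1/s)$. The level sets of $\re P_\infty$ have zero area, so the dilatation of $\psi$ tends to $0$ in measure on compact sets. By the compactness and convergence theorems for quasiconformal maps \cite{LV}, $\psi$ tends to the identity locally uniformly. So (ii) holds eventually as well, a contradiction.
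\end{proof}

\section{The realization theorem}\label{sec:real}

\begin{theorem}\label{thm:real}
Let $p',p''\in\Pcal$, and let $\Lambda$ be an increasing function with $\Lambda(r)\ge e^r$. Then there are a transcendental meromorphic function $g$ with $g(0)\ne\infty$ and $\sing(g^{-1})=S$, radii $r_m$ with $r_{m+1}\ge\Lambda(r_m)$, and profiles $p_r$, defined for large $r$, with the following properties.
\begin{enumerate}[\upshape(a)]
\item For large $m$ and $r_m\le r<r_{m+1}$, we have $A(2r,g)\ge2A(r,g)$ and $A(r,g)\le r^{3m}$.
\item For each $a$ and $k$, as $r\to\infty$ and uniformly for $|\tau|\le(\log r)^{-1/6}$,
\[
n^k(re^\tau,a,g)=(p_r(a,k)+o(1))A(r,g),\qquad A(re^\tau,g)=(1+o(1))A(r,g).
\]
\item The distance from $p_r$ to the segment $[p',p'']$ tends to $0$. For each $p\in\{p',p''\}$, we have $\sup_{r_m\le r<r_{m+1}}\|p_r-p\|\to0$ along a sequence of $m$.
\end{enumerate}
If $p',p''\in\Pcal_0$, then $g$ can be chosen entire.
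\end{theorem}

The proof occupies the rest of this section.

\subsection{The sequence of sheets}
Fix $a_0\in S$, with $a_0=\infty$ if $\infty\in S$. Let the \emph{root} $\Pi_1$ be a hub over $a_0$. Then $G_1(0)\ne\infty$.

A \emph{unit} is a finite tree of sheets of the following kind. It has a top sheet, which is a hub over $a_0$ and is glued upward to the root. For finitely many $a\ne a_0$, a \emph{connector} is glued upward to the top sheet; this is the sheet of a M\"obius map with $\infty\mapsto a_0$ and $0\mapsto a$. A hub over $a$ may be glued downward to this connector. Finally, any finite number of sheets of blocks $R$ are glued upward to the hub of the unit over $R(\infty)$. For a unit $U$ with $d_U$ sheets, put
\[
W_U:=\sum_{\Pi_j\subset U}w_j\ge\frac{d_U}\pi,\qquad
p_U:=\frac1{W_U}\sum_{\Pi_j\subset U}w_jp_j .
\]

Every $p\in\Pcal$ is a limit of profiles $p_U$. Indeed, approximate $p$ by a convex combination $\sum\lambda_ip_{R_i}$. Use $\lfloor n\lambda_i/w(R_i)\rfloor$ sheets of $R_i$, where $w(R_i)$ is the weight, together with the necessary hubs and connectors, and let $n\to\infty$. Any given extra connector can be included. If $p\in\Pcal_0$, only hubs over $\infty$ are needed, and no sheet has a pole.

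For $\nu\ge1$, choose a unit $U_\nu$ whose profile is within $1/\nu$ of $p'$ for odd $\nu$, and of $p''$ for even $\nu$. Arrange that every point of $S$ is an end value of some sheet. After the root we list copies of $U_1$, then copies of $U_2$, and so on. The sheets of each copy are numbered consecutively, each after the sheet to which it is glued. Let $m_\nu$ be the number of the last sheet in the last copy of $U_\nu$. We take so many copies of $U_\nu$ that
\begin{equation}\label{eq:slow}
W_{U_{\nu+1}}\le m_\nu^{1/10},\qquad \sum_{j\le m_{\nu-1}}w_j\le\frac{m_\nu}\nu ,
\end{equation}
where $m_0=1$. Thus, for large $m$, every unit that contains one of the first $m$ sheets has weight at most $m^{1/10}$.

\subsection{The positions}
Choose $t_2$, and put $L_2=1$ and $c_2=1$. Suppose that $t_2,\dots,t_{m-1}$ have been chosen. Take $L_m$ so large that Lemma~\ref{lem:round} holds with $L=L_m$, that
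\[
m^{-1/2}L_m>\max\{2t_{m-1},\sigma_m\},
\]
and that the conformal radius $c_m$ of the disc $X_{m-1}(2L_m)$ at $o$ is at least $4\Lambda(c_{m-1})$. The conformal radius is taken in the $g_{m-1}$-structure, with the local coordinate $\zeta$. The last requirement can be met because $X_{m-1}$, with this structure, is quasiconformally and hence conformally equivalent to $\C$. Then choose a permitted position $t_m\ge8L_{m-1}L_m$.

Let $X$ be the surface formed by all the sheets, and let $\tilde g:X\to\Ch$ be the resulting locally quasiregular map. The discs $X_m(t_{m+1}/2)$ exhaust $X$, and $\tilde g=g_m$ on them. So $X$ is simply connected. Give it the structure in which $\tilde g$ is holomorphic, and let $\iota$ map it conformally onto a disc centred at $0$ or onto $\C$, with $\iota(o)=0$ and $\iota'(o)=1$.

Let $r_m$ be the radius of the largest disc about $0$ contained in $\iota(X_{m-1}(2L_m))$. The Koebe theorem and the Schwarz lemma give $c_m/4\le r_m\le c_m$. Hence $r_{m+1}\ge\Lambda(r_m)$ and $\iota(X)=\C$. We define $g:=\tilde g\circ\iota^{-1}$. It is entire if no sheet has a pole.

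Put $s(r):=\max\{|Z(x)|:|\iota(x)|\le r\}$. This function is strictly increasing, and $s(r_m)=2L_m$. For $L_m\le s\le4L_{m+1}$ we have $L_ms\le t_{m+1}/2$, so Lemma~\ref{lem:round} applies to $\iota$. Let $m$ be large, and put $r=|\iota(1)|$, where $1$ denotes the point $u=1$. For $|\tau|\le m^{-3}$, the set $Y:=\{x:|\iota(x)|\le re^\tau\}$ satisfies
\begin{equation}\label{eq:sandwich}
\{|u|\le1-m^{-2}\}\subset Y\subset\{|u|\le1+m^{-2}\}.
\end{equation}
By \eqref{eq:bern}, it follows that $s/2\le s(r)\le2s$. Since $r$ depends continuously on $s$, every $r\in[r_m,r_{m+1})$ arises from some $s\in[L_m,4L_{m+1}]$. For each such $r$ we fix one such $s$.

\subsection{The main estimate}
In this subsection and the next, $m$ is large and the implied constants are absolute. By Lemma~\ref{lem:round}(i), we can write $P(u)=(\alpha+\beta u)\prod_{i=1}^{m-1}(u-u_i)$ with $|u_i|<m^{-3}$. Hence
\begin{equation}\label{eq:shape}
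P(u)=u^{m-1}(\alpha+\beta u)\bigl(1+O(m^{-2})\bigr)\quad(|u|\ge\tfrac12),\qquad
|\alpha|+|\beta|=1+O(m^{-2}).
\end{equation}
On the set $V:=\{|u|\le e^{1/m},\ |P(u)|\ge m^{-1/2}\}$ we therefore have $|u|\ge1/2$ and $|\alpha+\beta u|\ge m^{-1/2}/3$. Thus $uP'(u)/P(u)=m+O(m^{1/2})$ there, that is,
\begin{equation}\label{eq:dlog}
\mathrm d\log u=\frac{1+O(m^{-1/2})}m\,\mathrm d\log Z\qquad\text{on }V.
\end{equation}

Let $\mathcal U$ be the family of units all of whose sheets are among $\Pi_2,\dots,\Pi_{m-1}$. The remaining sheets of $X_m$ are the root and part of one unit, so their total weight is $O(m^{1/10})$. For $U\in\mathcal U$, put
\[
\mu_U:=\max\{|Z(x)|:x\in U,\ |u(x)|\le1+m^{-2}\}\le2s .
\]

\begin{lemma}\label{lem:unit}
There is an absolute constant $C$ such that, for $U\in\mathcal U$,
\[
U\cap\bigl\{m^{-1/2}s\le|Z|\le\mu_U\exp(-Cd_Um^{-1/2})\bigr\}\subset U\cap Y\subset U\cap\{|Z|\le\mu_U\}.
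\]
Moreover, $Q:=\sum_{U\in\mathcal U}W_U\mu_U$ satisfies $ms/20\le Q\le2m^{11/10}s$.
\end{lemma}

\begin{proof}
The second inclusion follows from \eqref{eq:sandwich}. For the first, note that $U$ is the Riemann surface of a polynomial of degree $d_U$, slit along one ray. So for $\sigma>2t_{m-1}$, the set $U\cap\{|Z|=\sigma\}$ is an arc along which $\arg Z$ changes by $2\pi d_U$. This arc meets the negative real axis of every sheet of $U$.

Let $x$ belong to the set on the left. Start at a point where the maximum $\mu_U$ is attained. Move along the arc $|Z|=\mu_U$ to the negative real axis of a sheet of $U$, then along this axis until $|Z|=|Z(x)|$, and then along the arc $|Z|=|Z(x)|$ to $x$. As long as the path stays in $V$, \eqref{eq:dlog} shows that $\log|u|$ changes by $O(d_Um^{-3/2})$ along the two arcs and decreases along the axis. Since $d_U\le\pi m^{1/10}$, we have $\log|u|<1/m$ throughout, and so the path never leaves $V$. At its end,
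\[
\log|u(x)|\le m^{-2}+O(d_Um^{-3/2})-\frac1{2m}\log\frac{\mu_U}{|Z(x)|}\le-2m^{-2},
\]
provided that $C$ is large enough. Thus $x\in Y$ by \eqref{eq:sandwich}.

The upper bound for $Q$ is clear. For the lower bound, the two leading coefficients of $P$ are $\beta$ and $\alpha+O(m^{-2})$. Hence the flat area of $\{|u|<1\}$ is
\[
s^2\iint_{|u|<1}|P'|^2\ge\pi(m-1)s^2\bigl(|\alpha|^2+|\beta|^2-o(1)\bigr)\ge\pi ms^2\bigl(\tfrac12-o(1)\bigr).
\]
Summing over the sheets, the same area is at most $\pi\sum_Ud_U\mu_U^2+O(m^{1/10}s^2)$. So $\sum_Ud_U\mu_U^2\ge ms^2/3$. As $\mu_U\le2s$ and $W_U\ge d_U/\pi$, we obtain $Q\ge ms/(6\pi)$.
\end{proof}

\subsection{Counting and growth}
Define
\[
p_r:=\frac1Q\sum_{U\in\mathcal U}W_U\mu_U\,p_U .
\]
For fixed $\nu$, the copies of $U_1,\dots,U_\nu$ contribute only $o(ms)$ to $Q$ as $m\to\infty$. Hence $\dist(p_r,[p',p''])\to0$. When $m=m_\nu+1$, \eqref{eq:slow} shows that the units other than the copies of $U_\nu$ contribute $O(ms/\nu)$. This proves (c).

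We now apply Lemma~\ref{lem:count} to the two sides of the inclusions in Lemma~\ref{lem:unit}. This is allowed because $m^{-1/2}s>\sigma_m$. Replacing the radii by $\mu_U$ causes an error $O(W_Ud_Um^{-1/2}s)$ for the unit $U$. Since $W_U\le m^{1/10}$ and $\sum d_U\le m$, these errors add up to $O(m^{3/5}s)$. The sheets outside $\mathcal U$ contribute $O(m^{1/10}s)$. As $Q\ge ms/20$, we get
\[
p_r(a^*,k^*)-O(m^{-2/5})\le\frac{n^k(re^\tau,a,g)}Q\le p_r(a,k)+O(m^{-2/5}),
\]
and in the same way $A(re^\tau,g)=(1+O(m^{-2/5}))Q$.

Fix $a$. For those $m$ with $a^*\ne a$, we have $p_r(a,k)=1$, and $a^*$ is within $1/m$ of $a$. Such points $a^*$ leave every finite set as $m\to\infty$. So $p_r(a^*,\infty)\to1$ by (c) and \eqref{eq:tail}. Finally, $(\log r)^{-1/6}\le m^{-3}$ for $r\ge r_m$ and large $m$, because $r_m\ge e^{r_{m-1}}$. This proves (b).

It also follows that $s(r)\le A(r,g)\le m^2s(r)$. In particular, $g$ is transcendental. By Lemma~\ref{lem:round}(ii), the set $\{|\iota|\le2r\}$ lies between $\{|u|\le3/2\}$ and $\{|u|\le5/2\}$. Therefore \eqref{eq:shape} and \eqref{eq:bern} give
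\[
\tfrac14(3/2)^{m-1}s(r)\le s(2r)\le4^ms(r).
\]
The left inequality yields $A(2r,g)\ge2A(r,g)$. Iterating the right one yields $s(r)=O(r^{2m})$, with a constant depending only on $g$. Hence $A(r,g)\le r^{3m}$, which proves (a).

\subsection{Singular values}
A critical point of $g$ comes from a critical point of some $G_j$ or from the end point of a slit. So all critical values lie in $S$. Each point of $S$ is an end value of some sheet, and is thus an asymptotic value along the imaginary axis of that sheet.

Suppose that $\tilde g\to v\notin S$ along a curve $\Gamma$ that leaves every compact subset of $X$. We claim that $\Gamma$ eventually leaves any given sheet $\Pi_j$. Choose a closed disc $D$ about $v$ that contains no critical or end value of $G_j$, and so small that the components of $G_j^{-1}(D)$ have diameter less than $1$. The modified strips are more than $1$ apart. Hence each component of the preimage of $D$ in $\Pi_j$ meets at most one slit. Each slit meets only finitely many components, because $\tilde g$ tends to an end value along it.

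A tail of $\Gamma$ lies in $\tilde g^{-1}(D)$. As the sheets form a tree, this tail can return to $\Pi_j$ only through the slit by which it left. Its visits to $\Pi_j$ are therefore confined to finitely many components, and hence to a compact set. This proves the claim.

Thus $\Gamma$ eventually stays in one branch of the tree below the root, then in one branch below the first sheet of that branch, and so on. The tree has depth at most $4$, so we reach a contradiction. Hence $\sing(g^{-1})=S$, and Theorem~\ref{thm:real} is proved. \qed

\section{Proof of the inverse problems}\label{sec:inverse}

Let $\ell(p)=\sum_ic_i\,p(a_i,k_i)$ be a finite real linear combination of evaluations, and put $N_\ell(r,f):=\sum_ic_iN^{k_i}(r,a_i,f)$. We say that $f$ \emph{realizes} $(p',p'')$ if, for every such $\ell$, the lower and upper limits of $N_\ell(r,f)/T(r,f)$ as $r\to\infty$ are the smaller and the larger of the numbers $\ell(p')$ and $\ell(p'')$.

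\begin{lemma}\label{lem:integrate}
The function $g$ of Theorem~\ref{thm:real} realizes $(p',p'')$. For a suitable $\Lambda$, it satisfies $T(r,g)\le r^{\phi(r)}$ for large $r$.
\end{lemma}

\begin{proof}
By (b), the quotient $N_\ell(r,g)/T(r,g)$ is, up to $o(1)$, an average over $t\le r$, with weight $A(t,g)\dd t/t$, of a function equal to $\ell(p_t)+o(1)$. By (c), all its limit points lie between $\ell(p')$ and $\ell(p'')$.

By (a), the total weight of $[1,r_m]$ is $O(A(r_m,g))$, whereas that of $[r_m,r_{m+1}]$ is at least $A(r_m,g)\log(r_{m+1}/r_m)$. So for $r=r_{m+1}$ the average concentrates on $[r_m,r_{m+1})$. By (c), both $\ell(p')$ and $\ell(p'')$ are limit points.

Choose $\Lambda$ so that $\phi(r)\ge4(x+1)$ whenever $r\ge\Lambda(x)$. For large $m$ and $r_m\le r<r_{m+1}$, we have $r\ge\Lambda(m-1)$. Hence
\[
T(r,g)\le A(r,g)\log r+O(1)\le r^{4m}\le r^{\phi(r)}.\qedhere
\]
\end{proof}

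\begin{proof}[Proof of Theorem~\ref{thm:defects}]
Put $e=2-\sum_a(\delta_a+\theta_a)$. For any two values, the sum of the two numbers $1-\delta_a-\theta_a$ is at least $e$. So there are numbers $e_a\ge0$, supported on two points of $S$, with $\sum e_a=e$ and $\delta_a+\theta_a+e_a\le1$. Define elementary distributions by
\[
\pi'_a(\log)=\delta_a+e_a,\quad\pi'_a(\infty)=\theta_a,\qquad
\pi''_a(\log)=\delta_a,\quad\pi''_a(\infty)=\theta_a+e_a,
\]
with the remaining mass on the type $1$. Both have total defect $2$. By Proposition~\ref{prop:elementary}, their profiles $p',p''$ lie in $\Pcal$, and they lie in $\Pcal_0$ if $\delta_\infty=1$. Any function $f$ that realizes $(p',p'')$ satisfies
\[
\delta(a,f)=\min\{\delta_a+e_a,\delta_a\}=\delta_a,\qquad
\theta(a,f)=\min\{\theta_a,\theta_a+e_a\}=\theta_a
\]
for all $a\in\Ch$. Theorem~\ref{thm:real} and Lemma~\ref{lem:integrate} now give the result.
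\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Put $\pi_a(k)=q_{a,k}$ and $\pi_a(\log)=\delta_a$, with the remaining mass on the type $\infty$. This distribution is admissible. By Proposition~\ref{prop:general}, we may apply Theorem~\ref{thm:real} with $p'=p''=p_\pi$. By Lemma~\ref{lem:integrate}, the resulting function satisfies the growth bound, and $N^k(r,a,g)/T(r,g)\to p_\pi(a,k)$ for all $a$ and $k$. The required limits follow from \eqref{eq:trunc}.
\end{proof}

\section{The dynamical counterpart}\label{sec:dyn}

We first show that composition with a function in $\Bcal$ preserves the data. We work in the logarithmic coordinates of Eremenko and Lyubich \cite{EL}.

Let $F\in\Bcal$ be such that $F(0)$ and the closure of the set of finite singular values lie in the open unit disc. For each component $V$ of $\{|F|>1\}$, there is a conformal map $\Psi_V$ of the right half plane onto $V$ with $F\circ\Psi_V=\exp$. Since $0\notin V$, a branch of $\log\Psi_V$ is defined and univalent. Fix $r$, and put $v_V:=\log(r/|\Psi_V|)$. For $|w|>1$,
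\[
N(r,w,F)=\sum_V\ \sum_{e^\zeta=w}v_V^+(\zeta).
\]
For $x>0$, let $B(x)$ be the mean of $N(r,w,F)$ over the circle $|w|=e^x$. By Jensen's formula,
\begin{equation}\label{eq:B}
B(x)=\sum_V\frac1{2\pi}\int_\R v_V^+(x+iy)\dd y
=\frac1{2\pi}\int_0^{2\pi}\bigl(\log|F(re^{it})|-x\bigr)^+\dd t=\int_x^\infty h(y)\dd y ,
\end{equation}
where $h(y)\in[0,1]$ is the proportion of the circle $|z|=r$ on which $\log|F|>y$. The last two expressions equal $T(r,F)$ at $x=0$.

\begin{lemma}\label{lem:equi}
There is an absolute constant $x_1$ such that for $x=\log|w|\ge x_1$, with $\varepsilon=x^{-1/5}$ and $H=x^{1/5}$,
\[
B(x+\varepsilon)-xB(x+H)\le N(r,w,F)\le B(x-\varepsilon)+xB(x+H).
\]
\end{lemma}

\begin{proof}
Fix $V$ and $\zeta$ with $e^\zeta=w$, and write $v=v_V$. Let $I(\xi)$ be the mean of $v^+$ over the segment $\xi+i[-\pi,\pi]$. By the Koebe distortion theorem for $\log\Psi_V$, there is $c\ne0$ such that
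\[
v(\zeta+\tau)-v(\zeta)=\re(c\tau)+O(|c||\tau|^2/x)\qquad(|\tau|\le x/2).
\]
If $|\arg(-c)|\le\varepsilon/10$, then $v(\zeta+\varepsilon+iy)\le v(\zeta)\le v(\zeta-\varepsilon+iy)$ for $|y|\le\pi$. Hence
\[
I(\zeta+\varepsilon)\le v^+(\zeta)\le I(\zeta-\varepsilon).
\]

Otherwise, either $\cos\arg c\ge1/2$ or $|\sin\arg c|\ge\varepsilon/20$. So for some $y_0\in\{0,\pm40H/\varepsilon\}$ we have $\re(c(H+iy_0))\ge|c|H/2$. The error term is $O(|c|x^{-1/5})$ at this distance. It follows that $v$ is larger on the segment $\zeta+H+iy_0+i[-\pi,\pi]$ than anywhere within distance $4$ of $\zeta$. Thus both $v^+(\zeta)$ and $I(\zeta+\varepsilon)$ are at most $I(\zeta+H+iy_0)$.

Now sum over $V$ and $\zeta$. For real $\tau$, the sum of all $I(\zeta+\tau)$ is $B(x+\tau)$. The segments used in the second case overlap at most $O(H/\varepsilon)\le x$ times, so their total contribution is at most $xB(x+H)$.
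\end{proof}

\begin{proposition}\label{prop:compose}
Let $F$ be as above, and let $g$ be given by Theorem~\ref{thm:real} with $\Lambda(r)\ge M(r,F)$. Then $g\circ F$ realizes $(p',p'')$.
\end{proposition}

\begin{proof}
Fix $a$ and $k$, and put $\alpha(x)=A(e^x,g)$ and $b(x)=n^k(e^x,a,g)$. The function $F$ is locally univalent where $|F|>1$. So, up to $O(T(r,F))$, the quantity $N^k(r,a,g\circ F)$ is the sum of $N(r,w,F)$ over the $a$-points $w$ of $g$ with $|w|>e^{x_1}$, taken with their truncated weights.

Apply Lemma~\ref{lem:equi}, \eqref{eq:B} and Fubini's theorem. By property (b), we have $b(y+O(y^{-1/5}))=b(y)+o(\alpha(y))$ as $y\to\infty$. By (a) and (b), we have $y\,b(y-y^{1/5}/2)=o(\alpha(y))$. Therefore
\[
N^k(r,a,g\circ F)=\int_0^\infty\bigl(b(y)+o(\alpha(y))\bigr)h(y)\dd y+O(T(r,F)),
\]
where the $o$-term refers to $y\to\infty$ and is uniform in $r$. The same argument applies to the measure obtained by pulling back spherical area under $g$. It gives this formula for $T(r,g\circ F)$, with $\alpha$ in place of $b$.

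Put $J(r)=\int_0^\infty\alpha(y)h(y)\dd y$. For every $y_0>0$,
\begin{equation}\label{eq:J}
J(r)\ge\alpha(y_0)B(y_0)\ge\alpha(y_0)\bigl(T(r,F)-y_0\bigr).
\end{equation}
Hence $T(r,F)=o(J(r))$, and the probability measures $\alpha(y)h(y)\dd y/J(r)$ move off to infinity as $r\to\infty$. So $N_\ell(r,g\circ F)/T(r,g\circ F)$ is, up to $o(1)$, the average with respect to this measure of a function equal to $\ell(p_{e^y})+o(1)$. By (c), its limit points lie between $\ell(p')$ and $\ell(p'')$.

Now take $r=r_m$. Then $h(y)=0$ for $y\ge\log r_{m+1}$. By (a), the integral of $\alpha h$ over $[0,\log r_m]$ is $O(\alpha(\log r_m))$. This is $o(J(r_m))$, by \eqref{eq:J} with $y_0=\log r_m$, because $F$ is transcendental. So the measure concentrates on $[\log r_m,\log r_{m+1})$, and (c) shows that both $\ell(p')$ and $\ell(p'')$ are limit points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directions}]
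By \cite[Lemmas~2.2 and~2.5 and Theorem~3.3]{HWY}, there are $F_0\in\Bcal$ and half strips $\Sigma_n$ with the following properties, after multiplying $F_0$ by a constant. The directions $\vartheta_n$ of the half strips are dense in $E$. Their union $\Omega$ omits a neighbourhood of $0$, and its set of limiting directions is $E$. The set $\{|F_0|>1/2\}$ has exactly one component in each $\Sigma_n$ and no others, and $F_0$ maps each component onto $\{|w|>1/2\}$ as a universal covering.

Let $p',p''$ be the profiles chosen in Section~\ref{sec:inverse} for the given data, and let $g$ be given by Theorem~\ref{thm:real} with $\Lambda(r)\ge M(r,F_0)$. Choose $0<\eta<1$ so that $|g|\le C$ on $\{|w|\le\eta\}$ for some $C$. Choose $\lambda>0$ so small that $\lambda^{-1}\Omega$ does not meet the disc $D=\{|z|<C+1\}$. Put
\[
f(z):=g\bigl(\eta F_0(\lambda z)\bigr).
\]
By Proposition~\ref{prop:compose}, $f$ realizes $(p',p'')$, and so it has the prescribed data. It is a covering over the complement of $\overline S\cup g(\{|w|\le\eta\})$. Hence $f\in\Bmer$, and $f\in\Bcal$ if $g$ is entire.

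We conclude as in \cite[Section~4]{HWY}. Outside $\lambda^{-1}\Omega$ we have $|f|\le C$. So $f(D)\subset D$, the disc $D$ lies in the Fatou set, and $\J(f)\subset\lambda^{-1}\Omega$. Thus a direction outside $E$ is neither a Julia limiting direction nor a Julia direction.

Conversely, by Picard's theorem, $g$ takes every value, with at most two exceptions, at some point $w$ with $|w|>\eta$. The function $f$ takes each such value on an unbounded subset of every $\lambda^{-1}\Sigma_n$. So each $\vartheta_n$ is a Julia direction. Since $\J(f)$ is infinite and backward invariant, each $\vartheta_n$ also belongs to $\Lcal(f)$. Both sets of directions are closed, and therefore both equal $E$.
\end{proof}

\end{document}
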